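\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\Nb}{\mathcal N}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}

\title[Existence of closed minimal surfaces]{Existence of closed minimal surfaces in Riemannian manifolds and CAT(1) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Every closed Riemannian manifold contains a closed geodesic. One minimizes length if the fundamental group is nontrivial, and otherwise one uses the min-max argument of Birkhoff, Lyusternik and Fet \cite{LF}. Both halves of this proof have analogues for surfaces. Sacks and Uhlenbeck \cite{SU1} found a branched minimal sphere in every closed manifold that is not aspherical. Schoen--Yau \cite{SY} and Sacks--Uhlenbeck \cite{SU2} minimized area when the manifold receives an incompressible map from a closed surface. For surfaces, however, the two cases are not known to be exhaustive. In dimension three the min-max theory of Pitts \cite{Pitts} always provides a minimal surface. In higher dimensions Almgren's theory \cite{Alm2} provides a stationary integral $2$-varifold. A recent preprint \cite{OAI} bounds the dimension of the singular set of such a varifold by one, but this does not make it a branched surface. As far as we know, it has remained open whether every closed Riemannian manifold contains a closed branched minimal surface.

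The same question makes sense for singular targets. Breiner, Fraser, Huang, Mese, Sargent and Zhang \cite{BFHMSZ} proved that a map from a closed Riemann surface into a compact locally CAT(1) space is homotopic to a harmonic map unless the space contains a conformal harmonic sphere. Breiner and Lakzian \cite{BL} described the bubbling in that setting. Meier, Vikman and Wenger \cite{MVW} obtained energy minimizing spheres in a much larger class of metric spaces with $\pi_2\neq0$. These existence theorems all come from minimization, and they need not produce any minimal surface in an aspherical space.

We answer the question in both settings.

\begin{theorem}\label{main}
Let $X$ be a compact locally CAT(1) space. Then either there is a nonconstant conformal harmonic map from a closed Riemann surface into $X$, or $H_k(\hat X;\Z)=0$ for every covering space $\hat X$ of $X$ and every $k\geq2$.
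\end{theorem}

Graphs show that the second alternative is needed. It never holds when $X$ is a closed manifold of dimension at least two.

\begin{corollary}\label{riem}
Every closed Riemannian manifold $N$ of dimension $n\geq2$ admits a branched minimal immersion of a closed surface. Suppose that $N$, or its orientation cover if $N$ is not orientable, has a triangulation with $\Delta$ simplices of dimension $n$. Then, whatever the metric, the surface can be chosen of genus at most $(n+1)\Delta/4$.
\end{corollary}

We make no claim about the area, the index or the branch points of this surface.

For smooth targets, min-max theories for maps from a \emph{fixed} surface have been developed by Jost \cite{Jost}, Colding--Minicozzi \cite{CM}, Zhou \cite{Zhou}, Rivi\`ere \cite{Riv} and Pigati--Rivi\`ere \cite{PR}. They need a topologically nontrivial family of such maps as input, and it is not clear where to find one in an aspherical manifold. For instance, a closed negatively curved manifold receives no map of nonzero degree from a product \cite{KL}. On the other hand, every $n$-manifold is swept out by the fibers of a generic map to $\R^{n-2}$, but the topology of these fibers changes. The main new point of this paper is that no min-max theory across changes of topology is needed. We assume that there is no minimal surface, and we use this assumption separately on each stratum of the sweepout.

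Here is the argument in more detail. Represent a homology class by a map from a $k$-dimensional pseudomanifold $P$, and slice $P$ by a generic piecewise linear map to $\R^{k-2}$. Every fiber, however degenerate, is a closed oriented surface with finitely many points identified, together with finitely many isolated points. Triangulate $\R^{k-2}$ so that the fibers over each open simplex form a product. If $X$ has no minimal surface, then a family of maps from one such fiber can be deformed, rel boundary, to a family of small area, provided that the area is already small on the boundary. We apply this over the vertices, then over the edges, and so on. The boundary condition holds at each stage because a fiber collapses onto the more degenerate fibers next to it. In the end all the fibers have small area, and Almgren's filling argument \cite{Alm1} shows that the class is zero.

The deformation must be constructed without a harmonic map equation. As in \cite{SU1} we perturb the exponent in the energy, and as in \cite{BFHMSZ} we replace the equation by convexity and by the cone over $X$. Local descent directions are glued by averaging, in the spirit of nonsmooth critical point theory \cite{DM}. We move the map and the conformal structure together, as Rupflin and Topping \cite{RT} do in the smooth case. A lower bound for the Hopf differential shows in advance that the conformal structure stays in a compact set, so degenerating surfaces have to be considered only for maps that are exactly harmonic.

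The paper is organized as follows. Section \ref{prelim} collects the results that we quote. Section \ref{compact} proves a compactness theorem for critical points of the perturbed energy, and the lower bound for the Hopf differential. Section \ref{deform} constructs the deformation, and Section \ref{slice} carries out the induction over the strata. Appendix \ref{app} contains the averaging estimates.

\section{Preliminary results}\label{prelim}

Throughout, $(X,d)$ is a compact connected length space that is locally CAT(1). After multiplying $d$ by a large constant we may assume that $X$ is CAT(1). We write $\B_r(Q)$ for closed balls in $X$, and we fix $\rho=1/4$. The letter $C$ denotes a constant that may change from line to line.

Let $(\Omega,\gamma)$ be a Riemannian surface. A Sobolev map $u:\Omega\to X$ has a pullback tensor $\pi^u$, a nonnegative quadratic form such that $\pi^u(Z,Z)^{1/2}$ is the speed of $u$ along almost every integral curve of a vector field $Z$; see \cite{KS} and \cite[Section 3]{BFHMSZ}. We set
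\[
|\nabla u|^2=\tr_\gamma\pi^u,\qquad E_p(u;U)=\int_U|\nabla u|^p\,d\mu_\gamma\qquad(2\leq p\leq3).
\]
The functionals $E_p$ and $\int\pi^u(Z,Z)$ are lower semicontinuous under uniform convergence. We write $d_\infty$ for the essential supremum of the distance between two maps. We will often use
\begin{equation}\label{elem}
x\leq x^{p/2}+(p-2)/2\qquad(x\geq0).
\end{equation}

A map is \emph{harmonic} if it locally minimizes $E_2$ among maps into a small ball \cite[Definition 2.1]{BFHMSZ}. Its Hopf differential is $\Phi=(\pi^u_{11}-\pi^u_{22}-2i\pi^u_{12})\,dz^2$, and it is \emph{conformal} if $\Phi=0$. By a \emph{minimal surface} in $X$ we mean a nonconstant conformal harmonic map from a closed connected Riemann surface. The following facts are in \cite{BFHMSZ}, whose arXiv numbering we use; the convexity statements go back to Serbinowski \cite{Ser}.

\begin{lemma}\label{facts}
Let $U$ be a Lipschitz domain and $r<\pi/4$.
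\begin{enumerate}
\item[(a)] The Dirichlet problem for finite energy maps $U\to\B_r(Q)$ has a unique solution, and it is locally Lipschitz. A finite energy harmonic map $U\to\B_r(Q)$ is this solution for its own trace \emph{(Lemma 2.2, Remark 3.2)}.
\item[(b)] Let $u_0,u_1:U\to\B_r(Q)$ have finite energy and the same trace. There is $w:U\to\B_r(Q)$ with that trace such that $E_2(w)\leq\frac12(E_2(u_0)+E_2(u_1))$ and $d(u_0,w)\leq\frac12d(u_0,u_1)+\frac18d^2(u_0,u_1)$ \emph{(Theorem B.1)}.
\item[(c)] Let $u:U\to\B_r(Q)$ and $R=d(u,Q)$. Let $f$ be Lipschitz with $0\leq f(R)\leq R$, and let $w(x)$ be the point at distance $f(R(x))$ from $Q$ on the geodesic to $u(x)$. Then $|\nabla w|^2\leq|\nabla u|^2-|\nabla R|^2+|\nabla f(R)|^2$ \emph{(Lemma A.4, Corollary A.5)}.
\item[(d)] The Hopf differential of a harmonic map is holomorphic. A conformal harmonic map of finite energy extends harmonically across a puncture. A harmonic map $\mathbb C\to X$ of finite energy is conformal, and so extends to $\Sp^2$ \emph{(Lemma 3.7, Theorem 3.6, Corollary 3.8)}.
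\end{enumerate}
\end{lemma}

The distance bound in (b) is read off from the construction. The map $w$ is obtained by moving the midpoint of $u_0$ and $u_1$ toward $Q$, from distance $R$ to distance $R'$, where $\sin R'=\cos(d(u_0,u_1)/2)\sin R$.

The next two lemmas are proved in Appendix \ref{app}. Their constants depend only on $X$.

\begin{lemma}[Averaging]\label{avg}
To each probability measure $m$ supported in some ball $\B_\eta(Q)$ with $\eta\leq1$ one can assign a point $[m]$, which lies in every such ball, with the following properties. We write $[\sum\lambda_iQ_i]$ when $m$ is a combination of point masses.
\begin{enumerate}
\item[(a)] $d([m],[m'])\leq CW_1(m,m')$, where $W_1$ is the Wasserstein distance.
\item[(b)] Let $u_i$ be Sobolev maps with $d_\infty(u_i,u)\leq\eta_i\leq1$ for some map $u$, and let $v=[\sum\lambda_iu_i]$ with constant weights. Then
\[
\pi^v\leq\Big(1+C\sum\lambda_i\eta_i^2\Big)\sum\lambda_i\pi^{u_i}.
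\]
The same holds with integrals in place of sums.
\item[(c)] If $d_\infty(u,w)\leq\eta\leq1$ and $\chi:\Omega\to[0,1]$ is Lipschitz, then $v=[(1-\chi)u+\chi w]$ satisfies
\[
|\nabla v|\leq(1+C\eta^2)\big((1-\chi)|\nabla u|+\chi|\nabla w|+d(u,w)|\nabla\chi|\big).
\]
\end{enumerate}
\end{lemma}

\begin{lemma}[Lipschitz approximation]\label{moll}
Let $u:\Omega\to X$ be continuous, let $w\in W^{1,p}(\Omega,X)$ satisfy $d_\infty(u,w)\leq\eta\leq1/2$, and let $U\Subset\Omega$. There are Lipschitz maps $w^l:U\to X$ with $\limsup_ld_\infty(u,w^l)\leq\eta$ and
\[
\limsup_{l\to\infty}\int\chi|\nabla w^l|^p\leq(1+C\eta^2)\int\chi|\nabla w|^p
\qquad\text{for all }0\leq\chi\in C_c(U).
\]
Moreover $w^l\to u$ locally uniformly on any open subset of $U$ where $w=u$.
\end{lemma}

We need some Teichm\"uller theory \cite{EE,Hub,Tr}. Let $\Sigma$ be a closed connected oriented surface. Identify its Teichm\"uller space $\T$ with a Euclidean space (a point, if $\Sigma=\Sp^2$), and represent $\tau\in\T$ by a metric $\gamma(\tau)$ of area one that depends smoothly on $\tau$. By the theorem of Earle and Eells, a continuous family of smooth conformal structures parametrized by a simplex has the form $\psi_s^*\gamma(\tau_s)$. Here $\tau_s$ is continuous, and the diffeomorphisms $\psi_s$ are continuous in the $C^\infty$ topology. The Teichm\"uller metric is given by a continuous Finsler norm and has compact closed balls. The dual norm is the $L^1$ norm on holomorphic quadratic differentials. The derivative of $E_2(u)$ with respect to the conformal structure is a constant multiple of the pairing of $\Phi$ with the Beltrami differential. So there is $c_0>0$ such that
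\begin{equation}\label{teich}
\|d_\tau E_2(u)\|=c_0\|\Phi\|_{L^1}\qquad\text{whenever $u$ is harmonic.}
\end{equation}

Finally, we use the deformation theorem of Federer and Fleming \cite{FF}, applied simplex by simplex as in \cite[Section 10.3]{Ep}. A cycle of small mass is deformed to a simplicial cycle of small mass, which must vanish. This gives the following.

\begin{lemma}\label{iso}
Let $L$ be a finite simplicial complex with regular unit simplices. There are $\epsilon_L,C_L>0$ such that, in any covering space $\hat L$, every compactly supported integral cycle $T$ of positive dimension with mass $\mathbf M(T)<\epsilon_L$ bounds a compactly supported integral current of mass at most $C_L\mathbf M(T)$. These currents compute the singular homology of $\hat L$.
\end{lemma}

\section{Compactness and gap theorem}\label{compact}

\begin{definition}
A continuous map $u:\Omega\to X$ with locally finite $E_p$ is \emph{$p$-critical} if, for each open $U\Subset\Omega$ with $\diam u(U)\leq\rho$,
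\[
E_p(w;U)\geq E_p(u;U)-o(d_\infty(u,w))\qquad\text{as }d_\infty(u,w)\to0,
\]
where $w$ ranges over the Sobolev maps that agree with $u$ off a compact subset of $U$.
\end{definition}

Harmonic maps are $2$-critical by Lemma \ref{facts}(a). If $u$ is $p$-critical and $w$ is as in the definition, then
\begin{equation}\label{semi}
E_p(u;U)\leq(1+C\eta^2)E_p(w;U)\qquad\text{whenever }d_\infty(u,w)\leq\eta\leq\eta_0,
\end{equation}
where $C$ and $\eta_0$ depend only on $X$. Indeed, by Lemma \ref{avg} the map $w_\lambda=[(1-\lambda)u+\lambda w]$ satisfies $d_\infty(u,w_\lambda)\leq C\lambda\eta$ and
\begin{equation}\label{path}
E_p(w_\lambda)\leq(1+C\lambda\eta^2)\big((1-\lambda)E_p(u)+\lambda E_p(w)\big),
\end{equation}
and \eqref{semi} follows on letting $\lambda\to0$.

\begin{lemma}\label{small}
Let $\gamma_j\to\gamma$ smoothly on a disc $B$, and let $p_j\to2$. Let $u_j:(B,\gamma_j)\to X$ be $p_j$-critical, with $\diam u_j(B)\leq\rho$ and $E_{p_j}(u_j)\leq A$. Then a subsequence converges locally uniformly to a harmonic map $u$, and
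\begin{equation}\label{strong}
|\nabla u_j|^{p_j}d\mu_{\gamma_j}\rightharpoonup|\nabla u|^2d\mu_\gamma,\qquad
\pi^{u_j}d\mu_{\gamma_j}\rightharpoonup\pi^ud\mu_\gamma
\end{equation}
as measures.
\end{lemma}

\begin{proof}
We begin with a maximum principle. Let $B'\Subset B$ be a disc, let $Q\in u_j(\partial B')$, and suppose $u_j(\partial B')\subset\B_\sigma(Q)$. On $B'$ apply Lemma \ref{facts}(c) with $f(R)=R-t(R-\sigma)_+$. This moves $u_j$ by at most $t$, and it lowers $|\nabla u_j|^2$ by at least $t|\nabla(R-\sigma)_+|^2$. Hence it lowers $E_{p_j}$ by at least $t\int_{B'}|\nabla(R-\sigma)_+|^{p_j}$. Since $u_j$ is critical, this integral vanishes, and so $u_j(B')\subset\B_\sigma(Q)$.

By \eqref{elem} the energies $E_2(u_j)$ are locally bounded. The Courant--Lebesgue lemma and the maximum principle now show that the $u_j$ are locally equicontinuous. Pass to a subsequence with $u_j\to u$ locally uniformly and $|\nabla u_j|^{p_j}d\mu_{\gamma_j}\rightharpoonup m$. By \eqref{elem} and lower semicontinuity, $m\geq|\nabla u|^2d\mu_\gamma$.

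Let $U\Subset B$ be a disc with $m(\partial U)=0$. Let $w\in W^{1,2}$ agree with $u$ off a compact set $S\subset U$, with $\eta=d_\infty(u,w)$ small. Choose $\chi\in C_c^\infty(U,[0,1])$ equal to $1$ near $S$, and take $w^l$ from Lemma \ref{moll}. Apply \eqref{semi} to $u_j$ and the competitor $[(1-\chi)u_j+\chi w^l]$, and estimate the competitor by Lemma \ref{avg}(c). Let $j\to\infty$ and then $l\to\infty$. The term $d(u_j,w^l)|\nabla\chi|$ tends to zero uniformly, so we obtain
\[
m(U)\leq(1+C\eta^2)\Big(\int_U(1-\chi)\,dm+\int_U\chi|\nabla w|^2d\mu_\gamma\Big).
\]
The choice $w=u$ gives $m=|\nabla u|^2d\mu_\gamma$. Any weak limit of the tensors $\pi^{u_j}d\mu_{\gamma_j}$ dominates $\pi^ud\mu_\gamma$ and has trace at most $m$, so \eqref{strong} follows. For general $w$ we get
\begin{equation}\label{limitsemi}
E_2(u;U)\leq(1+C\eta^2)E_2(w;U).
\end{equation}

It remains to show that $u$ is harmonic. Its image lies in some $\B_\rho(Q)$. On a disc $U'\Subset U$ let $w_0$ be the Dirichlet solution with the trace of $u$, and define $w_{n+1}$ by applying Lemma \ref{facts}(b) to $u$ and $w_n$. Then $d_\infty(u,w_n)\leq(5/8)^n$, and the energies on $U'$ satisfy
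\[
E_2(u)-E_2(w_n)\geq2^{-n}\big(E_2(u)-E_2(w_0)\big).
\]
By \eqref{limitsemi} the left side is at most $C(25/64)^n=o(2^{-n})$. Hence $E_2(u)\leq E_2(w_0)$.
\end{proof}

\begin{proposition}[Compactness]\label{cpt}
Suppose that $X$ contains no minimal sphere. Let $\Omega_j$ exhaust a surface $\Omega$, let $\gamma_j\to\gamma$ locally smoothly, and let $p_j\to2$. Let $u_j:(\Omega_j,\gamma_j)\to X$ be $p_j$-critical with $E_{p_j}(u_j)\leq A$. Then a subsequence converges locally uniformly to a harmonic map $u:\Omega\to X$, and \eqref{strong} holds.
\end{proposition}

\begin{proof}
Fix a small $\gamma$-ball $B_{2R}(x_0)\Subset\Omega$. For $x\in\overline{B_R(x_0)}$ let $r_j(x)$ be the largest $r\leq R$ with $\diam u_j(B_r(x))\leq\rho$. This is a positive continuous function of $x$. Choose $x_j$ to maximize $(R-d_\gamma(x,x_0))/r_j(x)$. If these maxima are bounded, then $r_j(x_0)$ is bounded below and Lemma \ref{small} applies near $x_0$.

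Otherwise, along a subsequence, $r_j=r_j(x_j)\to0$ and $r_j(\cdot)\geq r_j/2$ on balls $B_{R_jr_j}(x_j)$ with $R_j\to\infty$. Rescale the metric by $r_j^{-2}$ about $x_j$. This preserves criticality and multiplies the energy by $r_j^{p_j-2}\leq1$. By Lemma \ref{small} the rescaled maps subconverge locally uniformly to a harmonic map $\mathbb C\to X$ of energy at most $A$. The image of the unit disc has diameter $\rho$, so Lemma \ref{facts}(d) gives a minimal sphere, a contradiction.
\end{proof}

The analysis of the necks in the next proof is modeled on the smooth case \cite{CT,Zhu}; see also \cite{BL}.

\begin{theorem}[Gap theorem]\label{gap}
Suppose that $X$ contains no minimal surface of genus at most $g$. For $0<a<A$ there is $\theta_0>0$ such that every harmonic map $u$ from a closed Riemann surface of genus $g$ into $X$ with $a\leq E_2(u)\leq A$ satisfies $\|\Phi\|_{L^1}\geq\theta_0$.
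\end{theorem}

\begin{proof}
For $g=0$ there are no such maps, since $\Phi$ would vanish. Let $g\geq1$, and let $u_j:\Sigma_j\to X$ be harmonic with $E_2(u_j)\leq A$ and $\|\Phi_j\|_{L^1}\to0$. We show that $E_2(u_j)\to0$ along a subsequence.

Suppose $g\geq2$. Along a subsequence, the hyperbolic surfaces $\Sigma_j$ converge locally smoothly to a finite union $\Sigma^\circ$ of punctured closed surfaces of genus at most $g$; see \cite[Chapter IV]{Hum}. What is lost in the limit lies in a fixed number of collars, conformal to $[0,T_j]\times\Sp^1$ with $T_j\to\infty$. More precisely, the complement of the collars, together with their end segments of any fixed length, corresponds to a subset of a fixed compact set in $\Sigma^\circ$. If $g=1$, then along a subsequence the flat tori either converge or are obtained from one such long cylinder by gluing its ends.

Apply Proposition \ref{cpt} on $\Sigma^\circ$, and on $\R\times\Sp^1$ to any sequence of translates along a cylinder that does not stay near the end of a collar. Each limit is harmonic, has finite energy, and is conformal by \eqref{strong}. It extends across the punctures by Lemma \ref{facts}(d), so it is constant on each component. Therefore the energy outside the cylinders tends to zero. Also, on cylinder segments of any fixed length, the energy and the diameter of the image tend to zero uniformly.

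Consider a segment $S=[t_1,t_2]\times\Sp^1$ with $t_2-t_1\geq12$, on which $u=u_j$ has image of diameter at most $\rho$. Let $\Theta_i$ be the energy of the loop $u(t_i,\cdot)$, and let $Q_i$ be a point of this loop. The loop lies within $(2\pi\Theta_i)^{1/2}$ of $Q_i$. We build a competitor by contracting each loop to $Q_i$ over a unit length, and joining $Q_1$ to $Q_2$ by a geodesic in between. Lemma \ref{facts}(a) gives
\[
E_2(u;S)\leq C(\Theta_1+\Theta_2)+\frac{2\pi\,d^2(Q_1,Q_2)}{t_2-t_1-2}.
\]
Estimating $d(Q_1,Q_2)$ along the lines $[t_1,t_2]\times\{\phi\}$ and integrating in $\phi$, we find
\[
2\pi\,d^2(Q_1,Q_2)\leq\tfrac54(t_2-t_1)\int_S\pi^u(\partial_t,\partial_t)+C(\Theta_1+\Theta_2).
\]
Since $\pi^u(\partial_t,\partial_t)\leq\frac12(|\nabla u|^2+|\Phi|)$ and $t_2-t_1-2\geq\frac56(t_2-t_1)$, these two inequalities yield
\begin{equation}\label{neck}
E_2(u;S)\leq3\|\Phi\|_{L^1(S)}+C_0(\Theta_1+\Theta_2)
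\end{equation}
with an absolute constant $C_0$.

Put $\ell=\max\{12,4C_0\}$. Cut a cylinder into segments $S_0,\dots,S_n$ of length between $\ell$ and $2\ell$, and let $e_i=E_2(u_j;S_i)$. For $0<i<n$ choose loops in $S_{i\pm1}$ of energy at most $e_{i\pm1}/\ell$. For large $j$, \eqref{neck} gives
\[
e_i\leq3\|\Phi_j\|_{L^1(S_{i-1}\cup S_i\cup S_{i+1})}+\tfrac14(e_{i-1}+e_{i+1}).
\]
Summing, we get $\sum_ie_i\leq18\|\Phi_j\|_{L^1}+2(e_0+e_n)\to0$.
\end{proof}

\section{Deformation construction}\label{deform}

In this section we assume that \emph{$X$ contains no minimal surface of genus at most $g$.}

The tensor $\pi^{F_s}$ of a Lipschitz family of maps $F_s$ need not depend continuously on $s$. We therefore carry along a continuous upper bound for it.

\begin{definition}
Let $K$ be a closed surface, or a finite complex of convex cells of dimension at most two. A \emph{form} $h$ on $K$ is a bounded measurable nonnegative quadratic form on the surface, or on each cell of positive dimension. We put $\Area(h)=\int\sqrt{\det h}$, where the integral is over the two-dimensional part of $K$. A \emph{controlled family} over a compact polyhedron $D$ is a pair $(F,h)$ such that $F:D\times K\to X$ is Lipschitz, $s\mapsto h_s$ is an $L^\infty$-continuous family of forms, and $\pi^{F_s}\leq h_s$ almost everywhere for each $s\in D$.
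\end{definition}

\begin{theorem}[Deformation theorem]\label{def}
Let $\Sigma$ be a closed connected oriented surface of genus at most $g$, let $D$ be a simplex, and let $\Nb\subset D$ be closed. Let $(F,h)$ be a controlled family on $\Sigma$ over $D$ with $\Area(h_s)<\delta$ for $s\in\Nb$. Then there is a controlled family $(F',h')$ with $\Area(h'_s)\leq3\delta$ for all $s\in D$, which agrees with $(F,h)$ over $\Nb$. Moreover, $F$ and $F'$ are joined by a Lipschitz homotopy that is stationary over $\Nb$.
\end{theorem}

\begin{proof}
{\sc Step 1: Conformal structures.}
Fix a metric $\gamma_0$ on $\Sigma$. A conformal structure is described by the inverse $a$ of its metric with area form $d\mu_{\gamma_0}$. The energy of a form $h$ is then $\int\langle a,h\rangle\,d\mu_{\gamma_0}$, which is linear in $a$.

Let $s\in\Nb$. For small $\kappa>0$, the energy of $h_s$ in the measurable conformal structure of $h_s+\kappa\gamma_0$ is at most $2\Area(h_s+\kappa\gamma_0)<2\delta$. By approximation the bound $2\delta$ holds for a smooth structure, and it persists for nearby $s$. Average these tensors $a$ by a partition of unity on $D$, using an arbitrary structure on $D\setminus\Nb$. The average has determinant at least one, so normalizing it does not raise the energy. We obtain a continuous family of smooth conformal structures, which we write as $\psi_s^*\gamma(\tau_s)$.

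The diffeomorphisms $\psi_s$ remain fixed from now on. For a form $h$ and $(s,\tau)\in D\times\T$ define
\[
E_p(h;s,\tau)=\int_\Sigma(\tr_\gamma h)^{p/2}\,d\mu_\gamma,\qquad\gamma=\psi_s^*\gamma(\tau).
\]
This is convex in $h$. For a map $v$ we write $E_p(v;s,\tau)$ for $E_p(\pi^v;s,\tau)$. By construction $E_2(h_s;s,\tau_s)<2\delta$ on $\Nb$.

Fix $A>4\delta$ with $E_2(h_s;s,\tau_s)<A$ on $D$. By Theorem \ref{gap} and \eqref{teich}, there is $\theta>0$ such that
\begin{equation}\label{gap2}
\|d_\tau E_2(u;s,\tau)\|\geq3\theta
\end{equation}
for all $(s,\tau)\in D\times\T$ and all $\psi_s^*\gamma(\tau)$-harmonic maps $u$ with energy in $[3\delta,A]$. Let $\T_0$ be the closed $(4A/\theta+1)$-neighborhood of $\{\tau_s:s\in D\}$ in the Teichm\"uller metric. This set is compact, and it has been chosen before the exponent $p$.

\medskip
{\sc Step 2: A direction of descent.}

\begin{claim}\label{descent}
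For every $p>2$ sufficiently close to $2$ there is $\varepsilon>0$ with the following property. Let $(s,\tau)\in D\times\T_0$ and $0<t\leq\varepsilon$. Let $u:\Sigma\to X$ be Lipschitz, and let $h\geq\pi^u$ be a form with $3\delta\leq E_p(h;s,\tau)\leq A$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] $\|d_\tau E_p(h;s,\tau)\|\geq2\theta$.
\item[(ii)] There is a Lipschitz map $v$ with $d_\infty(u,v)\leq t$ and $E_p(v;s,\tau)\leq E_p(h;s,\tau)-\varepsilon t$.
\end{enumerate}
\end{claim}

Suppose that no $\varepsilon$ works for a given $p\in(2,3]$. Take counterexamples $(s_l,\tau_l,t_l,u_l,h_l)$ for $\varepsilon=1/l$. By Morrey's inequality we may assume that $u_l\to u$ uniformly, that $(s_l,\tau_l)\to(s,\tau)$, and that $E_p(h_l;s_l,\tau_l)\to e$. Let $w$ be Lipschitz with $d_\infty(u,w)<\eta$, where $\eta$ is small. The map $[(1-\lambda)u_l+\lambda w]$ with $\lambda=t_l/(C\eta)$ is within $t_l$ of $u_l$. Since (ii) fails, \eqref{path} gives
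\[
E_p(h_l)-t_l/l\leq(1+C\lambda\eta^2)\big((1-\lambda)E_p(h_l)+\lambda E_p(w)\big),
\]
with all energies taken at $(s_l,\tau_l)$. Subtract $E_p(h_l)$, divide by $\lambda$, and let $l\to\infty$. We obtain $e\leq(1+C\eta^2)E_p(w;s,\tau)$. By Lemma \ref{moll} this extends to all $w\in W^{1,p}$ with $d_\infty(u,w)\leq\eta$. Taking $w=u$ and using lower semicontinuity, we find $e=E_p(u;s,\tau)$. It follows that $u$ is $p$-critical.

Now suppose that this happens for a sequence $p_j\to2$, and apply Proposition \ref{cpt} to the resulting critical maps. Choose one counterexample sufficiently far out in each sequence, and relabel. We get parameters $(s_j,\tau_j)\to(s,\tau)$, maps $u_j$ converging uniformly to a harmonic map $u$, and forms $h_j\geq\pi^{u_j}$, such that
\[
E_{p_j}(h_j;s_j,\tau_j)\to E_2(u;s,\tau)\in[3\delta,A],\qquad
\|d_\tau E_{p_j}(h_j;s_j,\tau_j)\|<2\theta.
\]
Let $x_j$ be the trace of $h_j$. Any weak limit of the $h_j$ dominates $\pi^u$, and by \eqref{elem} its trace has total mass at most $E_2(u)$. Hence $h_j\rightharpoonup\pi^u$ and $\int x_j\to E_2(u)$. Using \eqref{elem} once more, $x_j^{p_j/2}-x_j\to0$ in $L^1$, and therefore $x_j^{p_j/2-1}h_j\rightharpoonup\pi^u$. If $\dot\gamma$ is the variation of the metric and $x=\tr_\gamma h$, then the variation of $E_p(h)$ is
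\[
\int_\Sigma x^{p/2-1}\Big(\tfrac12\,x\tr_\gamma\dot\gamma-\tfrac p2\langle h,\dot\gamma\rangle\Big)d\mu_\gamma.
\]
So $d_\tau E_{p_j}(h_j)\to d_\tau E_2(u)$, which contradicts \eqref{gap2}. The claim is proved.

\medskip
{\sc Step 3: One round of descent.}
Fix $p$ as in the claim, so close to $2$ that $p-2\leq4\delta$ and that the continuous function $e(s)=E_p(h_s;s,\tau_s)$ satisfies
\begin{equation}\label{state}
e\leq A\ \text{ on }D,\qquad e\leq2\delta\ \text{ on }\Nb.
\end{equation}
On a compact neighborhood of $\T_0$, the first and second $\tau$-derivatives of $E_p(h;s,\tau)$ are bounded by a constant times $E_p(h;s,\tau)$. So there is $C_1$ such that a step of norm $t'\leq1/C_1$ from a point of $\T_0$ changes any energy that is at most $A$ by at most $C_1t'$. For small $t>0$ put $t'=\varepsilon t/(C_1+\theta)$.

Consider any controlled family $(F,h)$ and any continuous $\tau_s\in\T_0$ that satisfy \eqref{state}, and suppose $M=\max e\geq4\delta$. The constants below do not depend on this family. Choose a Lipschitz function $\chi:D\to[0,1]$ with $\chi=0$ on $\{e\leq2\delta\}$ and $\chi=1$ on $\{e\geq3\delta\}$. The covector $d_\tau E_p(h_s;s,\tau_s)$ is continuous in $s$. By a partition of unity there is a continuous vector $\xi_s$ of norm at most one at $\tau_s$, with $d_\tau E_p(\xi_s)\geq\theta$ wherever $\|d_\tau E_p\|\geq2\theta$. Set
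\[
\tau'_s=\tau_s-t'\chi(s)\xi_s .
\]
For each $s$ there is a Lipschitz map $v_s$ with
\begin{equation}\label{better}
d_\infty(F_s,v_s)\leq t,\qquad E_p(v_s;s,\tau_s')\leq M-\theta t'+Ct^2 .
\end{equation}
Indeed, if $e(s)<3\delta$, then $E_p(h_s;s,\tau'_s)\leq3\delta+C_1t'\leq M-\theta t'$ for small $t$, and we take $v_s=F_s$. If $e(s)\geq3\delta$ and (i) holds, we take $v_s=F_s$ and use Taylor's formula. If $e(s)\geq3\delta$ and (ii) holds, we take the map given by (ii) and use $\varepsilon t-C_1t'=\theta t'$.

For a fixed $v_s$, the inequalities \eqref{better} persist at nearby parameters if we replace $t$ by $2t$ in the first and $C$ by $C+1$ in the second. Cover $D$ by finitely many such neighborhoods, with maps $v_i$, and let $\lambda_i$ be a subordinate Lipschitz partition of unity. Define
\begin{align*}
F'_s&=\Big[(1-\chi(s))F_s+\chi(s)\sum_i\lambda_i(s)v_i\Big],\\
h'_s&=(1+C\chi(s)t^2)\Big((1-\chi(s))h_s+\chi(s)\sum_i\lambda_i(s)\pi^{v_i}\Big).
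\end{align*}
By Lemma \ref{avg}, $(F',h')$ is a controlled family. Nothing has changed over $\Nb$, and multiplying $\chi$ by a parameter in $[0,1]$ gives a Lipschitz homotopy from $F$ to $F'$. Recall that $E_p$ is convex in the form, and that $e(s)<3\delta$ wherever $\chi(s)<1$. Therefore
\[
\max_sE_p(h'_s;s,\tau'_s)\leq(1+Ct^2)(M-\theta t'+Ct^2)\leq M-\theta t'/2,
\]
provided that $t$ is small. We fix such a $t$, so small that also $t'\leq1/4$ and the Teichm\"uller distance from $\tau_s$ to $\tau'_s$ is at most $2t'$.

\medskip
{\sc Step 4: Iteration.}
Repeat Step 3 as long as $M\geq4\delta$. Each round lowers $M$ by at least $\theta t'/2$, so there are at most $2A/(\theta t')$ rounds. In total each $\tau_s$ moves by at most $4A/\theta$, so it does stay in $\T_0$. At the end $E_p(h'_s)<4\delta$ for all $s$. By \eqref{elem}, $2\Area(h'_s)\leq E_2(h'_s)\leq6\delta$.
\end{proof}

We now allow the surface to be singular. A finite cell complex $K$ is a \emph{pinched surface} if there are a closed oriented piecewise linear surface $\Sigma$, possibly empty or disconnected, and a piecewise linear map $\nu:\Sigma\to K$ with the following property: for some finite set $Z\subset K$, the set $\nu^{-1}(Z)$ is finite and $\nu$ is a homeomorphism from $\Sigma\setminus\nu^{-1}(Z)$ to $K\setminus Z$. The genus of $K$ is the largest genus of a component of $\Sigma$.

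\begin{corollary}\label{pinched}
Let $K$ be a pinched surface of genus at most $g$, and let $n$ be the number of components of $\Sigma$. Let $D$ be a simplex and let $F:D\times K\to X$ be continuous. Suppose that over $\partial D$ we are given forms $h_s$ with $\Area(h_s)<\delta$ that make $(F,h)$ a controlled family. Then there is a controlled family $(F',h')$ over $D$ that agrees with $(F,h)$ over $\partial D$, such that $F'$ is homotopic to $F$ rel $\partial D\times K$ and $\Area(h'_s)<(3n+1)\delta$ for all $s$.
\end{corollary}

\begin{proof}
After a homotopy rel $\partial D\times K$, we may assume that over a collar of $\partial D$ the map $F$ is pulled back from $\partial D$ by the collar projection. Averaging the values of $F$ with a fine Lipschitz partition of unity, we make $F$ Lipschitz without changing it over a smaller collar. Pull $h$ back to that collar, and add a large multiple of the Euclidean metric of the cells, cut off near $\partial D$. We get a controlled family $(F,h)$ over $D$ with $\Area(h_s)<\delta$ on a closed collar $\Nb$. If $D$ is a point, then $\Nb$ is empty.

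Identify $\Sigma$ with a smooth surface by a bi-Lipschitz map, and apply Theorem \ref{def} to the pullback of $(F,h)$ to each component. We obtain a Lipschitz homotopy $G_t:D\times\Sigma\to X$, $0\leq t\leq1$, which is stationary over $\Nb$ and starts at the pullback of $F$. We also obtain forms $h^1_s$ of area at most $3n\delta$ that control $G_1$.

The map $G_1$ may not descend to $K$. To correct this, let $r$ be the distance from $\nu^{-1}(Z)$, put $\zeta=\min\{1,r/\kappa\}$ for small $\kappa>0$, and define
\[
F'(s,x)=G_{\zeta(x)}(s,x).
\]
Both $F'$ and the homotopy $G_{t\zeta(x)}(s,x)$ descend to $D\times K$; at isolated points of $K$ we keep $F$. They agree with $F$ over $\Nb$. On the discs $\{r<\kappa\}$ we have
\[
\pi^{F'_s}\leq C(\kappa^{-2}dr^2+|dx|^2),
\]
with $C$ independent of $\kappa$. Choose a continuous $b:D\to[0,1]$ that vanishes on $\partial D$ and equals $1$ off $\Nb$. Obtain $h'_s$ from $h^1_s$ by adding $b(s)$ times the above bound on these discs. The area of $h'_s$ on the discs is $O(\kappa)$, so the required estimate holds for small $\kappa$. On the edges of $K$, add to $h_s$ a large multiple of $b(s)$ times the Euclidean metric.
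\end{proof}

\section{Slicing construction}\label{slice}

A \emph{closed oriented $k$-pseudomanifold} is a finite simplicial complex $P$ that is a union of coherently oriented $k$-simplices, in which each $(k-1)$-simplex lies in exactly two $k$-simplices. Every integral homology class of a space is the image of the fundamental class $[P]$ of some such $P$. Theorem \ref{main} is therefore a consequence of the following more precise statement.

\begin{theorem}\label{precise}
Let $\hat X$ be a covering space of a compact locally CAT(1) space $X$. Let $P$ be a closed oriented $k$-pseudomanifold, $k\geq2$, with $\Delta$ simplices of dimension $k$. If there is a continuous map $\hat F:P\to\hat X$ with $\hat F_*[P]\neq0$, then $X$ contains a minimal surface of genus at most $(k+1)\Delta/4$.
\end{theorem}

\begin{proof}
Let $g$ be the integer part of $(k+1)\Delta/4$, and suppose that $X$ contains no minimal surface of genus at most $g$. Let $F:P\to X$ be the projection of $\hat F$. Homotopies of $F$ lift to homotopies of $\hat F$. We will show that $\hat F_*[P]=0$.

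\medskip
{\sc Step 1: The fibers.}
Map the vertices of $P$ to $\R^{k-2}$ so that any $k-1$ of them have affinely independent images, and extend linearly to $f:P\to\R^{k-2}$. Then $f$ is injective on each simplex of dimension at most $k-2$, and it has full rank on each simplex of dimension at least $k-2$.

\begin{claim}\label{fibers}
Every fiber $K=f^{-1}(y)$ is a pinched surface of genus at most $g$.
\end{claim}

The fiber meets the $(k-2)$-skeleton in a finite set $Z$. It meets each open $(k-1)$-simplex in an open segment or not at all, and each open $k$-simplex in an open convex polygon or not at all. Since $Z$ is finite, the sides of the polygons are among these segments. Since $f$ has full rank on the $(k-1)$-simplices, each segment is a side of exactly two polygons. Orient the polygons using the orientations of $P$ and $\R^{k-2}$; then the two polygons induce opposite orientations on their common side. Gluing the closed polygons along their sides gives a closed oriented surface $\Sigma$, with a map $\nu:\Sigma\to K$ as required. This surface has at most $(k+1)\Delta/2$ edges, which bounds its first Betti number. The claim follows.

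Now subdivide $P$, and triangulate a ball $B\subset\R^{k-2}$ that contains $f(P)$ in its interior, so that $f:P\to B$ is simplicial \cite{RS}. For $k=2$, $B$ is a point. Let $\sigma$ be a simplex of $B$ with vertices $b_0,\dots,b_i$. A simplex of $P$ that maps onto $\sigma$ is a join $S_0*\dots*S_i$ with $f(S_j)=b_j$. The products $S_0\times\dots\times S_i$ are the cells of a complex $K_\sigma$, which is isomorphic to the fiber over the barycenter of $\sigma$. Using barycentric coordinates on $\sigma$, define
\[
q_\sigma:\sigma\times K_\sigma\to P,\qquad q_\sigma\big((t_j),(x_j)\big)=\sum_jt_jx_j .
\]
For a face $\sigma'\subset\sigma$, forgetting factors gives a map $p_{\sigma\sigma'}:K_\sigma\to K_{\sigma'}$ that sends each cell affinely onto a cell. These maps are compatible with composition, and
\begin{equation}\label{glue}
q_\sigma=q_{\sigma'}\circ(\mathrm{id}\times p_{\sigma\sigma'})\qquad\text{on }\sigma'\times K_\sigma .
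\end{equation}
Let $P_i$ be the preimage of the $i$-skeleton of $B$. It is a subcomplex of $P$, obtained from $P_{i-1}$ by attaching the products $\sigma\times K_\sigma$, $\dim\sigma=i$, along $\partial\sigma\times K_\sigma$.

\medskip
{\sc Step 2: Making all the fibers small.}

\begin{claim}\label{thin}
Let $\delta>0$. After a homotopy of $F$, there are forms $h^\sigma_s$ of area less than $\delta$ such that $(F\circ q_\sigma,h^\sigma)$ is a controlled family for every simplex $\sigma$ of $B$, and
\begin{equation}\label{compat}
h^\sigma_s=p_{\sigma\sigma'}^*h^{\sigma'}_s\qquad\text{for }s\in\sigma'\subset\sigma .
\end{equation}
\end{claim}

We show by induction on $i$ that this can be achieved, for every $\delta>0$, over the $i$-skeleton of $B$. For $i=0$, apply Corollary \ref{pinched} with $D$ a point, and extend the homotopy from $P_0$ to $P$.

Suppose that it has been achieved over the $(i-1)$-skeleton with a bound $\delta'$, and let $\dim\sigma=i$. Define $h^\sigma$ over $\partial\sigma$ by \eqref{compat}. By induction these definitions agree where faces meet, and by \eqref{glue} they make $F\circ q_\sigma$ a controlled family over $\partial\sigma$. A $2$-cell of $K_\sigma$ is either mapped isomorphically onto a $2$-cell of $K_{\sigma'}$ or collapsed. In the second case the pulled back form is degenerate and contributes no area. So over $\partial\sigma$ the area is less than $m\delta'$, where $m\geq1$ bounds the number of $2$-cells in each $K_\sigma$.

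By Claim \ref{fibers} we may apply Corollary \ref{pinched} to $\sigma\times K_\sigma$. The homotopy is rel $\partial\sigma\times K_\sigma$, so doing this for all $i$-simplices gives a homotopy on $P_i$ rel $P_{i-1}$, which we extend to $P$. The new areas are less than $C\delta'$, where $C$ depends only on the complexes $K_\sigma$. Since $\delta'$ was arbitrary, the induction is complete.

\medskip
{\sc Step 3: Filling.}
Cover $X$ by finitely many open balls of radius $1/10$, and let $L$ be the nerve of this cover. A Lipschitz partition of unity gives a Lipschitz map $\alpha:X\to L$. Averaging the centers of the balls gives a map $\beta:L\to X$, and $\beta\alpha$ is homotopic to the identity along short geodesics. Let $\hat L$ be the pullback of the covering $\hat X$ by $\beta$. Then $\alpha$ and $\beta$ lift to maps $\hat\alpha:\hat X\to\hat L$ and $\hat\beta:\hat L\to\hat X$, with $\hat\beta\hat\alpha$ homotopic to the identity. So it suffices to show that $(\hat\alpha\hat F)_*[P]=0$. We take $F$ as in Claim \ref{thin}, with $\delta$ to be chosen.

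Orient the top-dimensional simplices $\sigma$ of $B$ by the orientation of $\R^{k-2}$. For each of them let $Y_\sigma$ be the fundamental cycle of $K_\sigma$, so that $[P]=\sum_\sigma(q_\sigma)_\#(\sigma\times Y_\sigma)$. Since $\partial[P]=0$, two adjacent top-dimensional simplices give the same push-forward cycle over their common face. Any two top-dimensional simplices that contain a simplex $\sigma'$ are joined by a chain of adjacent ones that contain $\sigma'$. Hence
\[
Y_{\sigma'}=(p_{\sigma\sigma'})_\#Y_\sigma
\]
does not depend on the top-dimensional simplex $\sigma\supset\sigma'$. Its coefficients are at most $m$ in absolute value.

Take a fine subdivision of $B$. For an oriented simplex $c$ of the subdivision, let $\sigma$ be the smallest simplex of $B$ containing it, and define the integral current
\[
T_c=(\hat\alpha\circ\hat F\circ q_\sigma)_\#(c\times Y_\sigma).
\]
Extend this definition linearly to chains. By \eqref{glue} we have $\partial T_c=T_{\partial c}$. The cycle $T_B$ represents $(\hat\alpha\hat F)_*[P]$, and $T_c=0$ for $c\subset\partial B$. If $c$ is a vertex, then $\mathbf M(T_c)\leq C\delta$ with $C=m\operatorname{Lip}(\alpha)^2$. If $\dim c\geq1$, the same bound holds once the subdivision is fine enough, because the maps $F\circ q_\sigma$ are Lipschitz and the volume of $c$ is small.

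We construct currents $W_c$, by induction on $\dim c$, such that
\[
\partial W_c=T_c-W_{\partial c},\qquad\mathbf M(W_c)\leq C'\delta,
\]
and $W_c=0$ for $c\subset\partial B$. At each stage $T_c-W_{\partial c}$ is a cycle. Its mass is at most a constant times $\delta$, since $c$ has at most $k$ facets. The constants depend only on $C$, $C_L$ and $k$. So if $\delta$ was chosen small enough, Lemma \ref{iso} provides $W_c$ at every stage. Summing over the top-dimensional simplices gives $T_B=\partial W_B$. Thus $\hat F_*[P]=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{riem}]
We may assume that $N$ is connected. After scaling, $N$ is locally CAT(1). Apply Theorem \ref{precise} with $X=N$, with $P=\hat X$ equal to $N$ or its orientation cover, and with $\hat F$ the identity. A locally energy minimizing map from a surface into $N$ is smooth, and a nonconstant conformal harmonic map is a branched minimal immersion \cite{SU1}.
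\end{proof}

\appendix
\section{Averaging estimates}\label{app}

The use of the cone below is taken from the proof of \cite[Lemma 2.3]{BFHMSZ}.

\begin{proof}[Proof of Lemma \ref{avg}]
Let $\mathcal C(X)$ be the cone over $X$, with the metric
\[
\mathsf D^2\big((Q,r),(Q',r')\big)=r^2+r'^2-2rr'\cos\min\{d(Q,Q'),\pi\}.
\]
It is a complete CAT(0) space \cite[II.3.14]{BH}. Identify $X$ with the set $\{r=1\}$. There $\mathsf D\leq d\leq C\mathsf D$, and $\mathsf D/d\to1$ as $d\to0$. Barycenters in a complete CAT(0) space satisfy Jensen's inequality and are $1$-Lipschitz with respect to $W_1$ \cite[Section 6]{Sturm}.

Let $m$ be supported in $\B_\eta(Q)$, and write its barycenter in $\mathcal C(X)$ as $([m],r_m)$. The function $r$ is convex, so $r_m\leq1$. The function $-r\cos\min\{d(\cdot,Q),\pi\}$ is the Busemann function of the ray through $Q$, so it is convex too. Hence
\begin{equation}\label{radius}
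r_m\cos\min\{d([m],Q),\pi\}\geq\int\cos d(\cdot,Q)\,dm\geq1-\frac12\int d^2(\cdot,Q)\,dm\geq\frac12 .
\end{equation}
This shows that $[m]$ is well defined and lies in $\B_\eta(Q)$. The formula for $\mathsf D$ gives
\begin{equation}\label{contr}
\sqrt{r_mr_{m'}}\;\mathsf D([m],[m'])\leq\mathsf D\big(([m],r_m),([m'],r_{m'})\big)\leq W_1(m,m').
\end{equation}
Part (a) follows from \eqref{radius} and \eqref{contr}.

In (b), the measures at two points $x,y$ are at $W_1$-distance at most $\sum\lambda_id(u_i(x),u_i(y))$. In (c), they are at distance at most
\[
(1-\chi(x))\,d(u(x),u(y))+\chi(x)\,d(w(x),w(y))+|\chi(x)-\chi(y)|\,d(u(y),w(y)).
\]
Insert these bounds in \eqref{contr}, bound $r_m$ from below by \eqref{radius}, and differentiate along almost every integral curve of a vector field. Then (b) follows from the Cauchy--Schwarz inequality. Part (c) follows from Minkowski's inequality, applied to the two vectors of an orthonormal frame.
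\end{proof}

\begin{proof}[Proof of Lemma \ref{moll}]
Choose compactly supported vector fields $V_1,\dots,V_n$ that span the tangent planes near $\overline U$. For $y\in\R^n$ let $\varphi_y$ be the time-one flow of $\sum y_iV_i$. Fix a smooth compactly supported probability density $\omega$ on $\R^n$. For large $l$ define
\[
w^l(x)=\Big[\int w(\varphi_{y/l}(x))\,\omega(y)\,dy\Big].
\]
Since $u$ is continuous, the measure in brackets is supported in $\B_{\eta+o(1)}(u(x))$. Where $w=u$ near $x$, it is supported in $\B_{o(1)}(u(x))$. This gives the statements about distances.

The map $y\mapsto\varphi_{y/l}(x)$ is a submersion on the support of $\omega$. So the push-forward of $\omega$ has a density that is smooth in $x$, and the measure in brackets is a Lipschitz function of $x$ in total variation. By Lemma \ref{avg}(a), $w^l$ is Lipschitz. Finally, Lemma \ref{avg}(b) and Jensen's inequality give
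\[
|\nabla w^l|^p\leq(1+C\eta^2+o(1))\int|\nabla(w\circ\varphi_{y/l})|^p\,\omega(y)\,dy .
\]
Multiply by $\chi$, integrate, and use that $\varphi_{y/l}$ tends smoothly to the identity.
\end{proof}

\end{document}
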